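\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\hg}{\hat\gamma}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Capa}{cap}

\title{Universality of the scaling limit of the three-dimensional\\ uniform spanning tree and its intrinsic metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniform spanning tree of every three-dimensional periodic network converges under rescaling, as a measured, rooted real tree embedded in Euclidean space, and that the limit is the one obtained from $\Z^3$. No symmetry is assumed other than periodicity, and no subsequence is taken. The normalisation of the intrinsic metric is regularly varying, and its index is the growth exponent $\beta$ of loop-erased random walk on $\Z^3$. In particular, loop-erased random walk on any such network has growth exponent $\beta$ and converges in the natural parametrisation. We also characterise that parametrisation: up to a constant, it is the only integrable length measure on the limiting curve that is local and translation invariant.
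\end{abstract}

\section{Introduction}

In the plane, the scaling limits of the loop-erased random walk (LERW) and the uniform spanning tree (UST) do not depend on the lattice. Both are described by Schramm--Loewner evolutions, and the arguments that identify them ask little of the underlying walk beyond convergence to Brownian motion \cite{LSW,Schramm,YY}. No comparable description is available in three dimensions, where the theory has been developed almost entirely on the cubic lattice.

Kozma \cite{Kozma} constructed the scaling limit of the trace of LERW on $\Z^3$. Shiraishi \cite{Shi} proved that its growth exponent $\beta\in(1,5/3]$ exists, and Li and Shiraishi \cite{LS1,LS} obtained convergence in the natural parametrisation. From these results, Angel, Croydon, Hern\'andez-Torres and Shiraishi \cite[Theorem 1.1]{ACHS} deduced that the UST of $\Z^3$, with its intrinsic metric, volume and embedding, converges along the meshes $\delta=2^{-n}$. Hern\'andez-Torres, Li and Shiraishi \cite{HLS} later removed the restriction to dyadic meshes, and identified the natural parametrisation with Minkowski content.

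Less is known about other graphs. Kozma's method compares the traces of LERW on two graphs that admit what he calls an isotropic interpolation. Recently Cai, Li and Shiraishi \cite{CLS}, building on \cite{Cai}, characterised the law of the limiting trace in terms of the Brownian loop soup, as conjectured in \cite{SS}. They announce work with Croydon on the universality of the UST in Schramm's path ensemble topology. These statements concern paths as sets, and do not control their lengths. The purpose of this article is to prove universality for the whole structure, including the intrinsic metric.

We first describe the setting. A \textbf{periodic network} is a connected graph $G=(V,E)$ with $0\in V\subset\R^3$, whose edges carry conductances $c(e)>0$ and lengths $\ell(e)\in(0,1]$. These data are required to be invariant under translation by a lattice $\Gamma$ of rank three, with finitely many orbits of vertices and edges. The random walk given by the conductances satisfies an invariance principle with non-degenerate covariance. After applying a linear map to $V$, we may and do assume that this covariance is a multiple of the identity. We write $v_G$ for the Euclidean volume per vertex.

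Let $\U$ be the wired spanning forest of $G$, in which a finite tree is weighted by the product of its conductances. It is almost surely a one-ended tree \cite[Chapter 10]{LP}. We regard it as a real tree in which $e$ is a segment of length $\ell(e)$. We write $d_\U$ for its metric, $\mu_\U$ for counting measure on the vertices, $\phi_\U$ for the piecewise linear map into $\R^3$, and $\rho_\U=0$ for the root. The infinite path in $\U$ from $x$ is denoted by $\gamma^x$; it is an infinite LERW. Let $|\gamma^x\cap B|$ be the total length of the edges of $\gamma^x$ that start in $B$, let $B(z,r)$ be a Euclidean ball, $B(r)=B(0,r)$, and set
\[
L(R):=\bE\,|\gamma^0\cap B(R)|.
\]

\subsection{Scaling limits of the UST on periodic networks}

Let $\underline\T$ be the scaling limit of the UST of $\Z^3$ from \cite{ACHS}. Let $\hg$ be the scaling limit of infinite LERW on $\Z^3$, let $\sigma$ be its natural length measure (see Section \ref{sec:inputs}), and put $\kappa:=\bE\,\sigma(B(1))$.

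\begin{thm}\label{thm:main}
For every periodic network, as $\delta\to0$,
\[
\Big(\U,\ \frac{\kappa}{L(1/\delta)}\,d_\U,\ v_G\delta^3\mu_\U,\ \delta\phi_\U,\ \rho_\U\Big)\longrightarrow\underline\T
\]
in distribution. This holds in the local Gromov--Hausdorff--Prohorov topology with the locally uniform topology for the embedding, and in the path ensemble topology. Moreover, $L(\lambda R)/L(R)\to\lambda^\beta$ as $R\to\infty$, for every $\lambda>0$.
\end{thm}

\begin{rem}
The theorem applies to the face-centred and body-centred cubic lattices, to the diamond lattice, and to $\Z^3$ with any periodic finite-range conductances. It also applies to every Cayley graph of a group of cubic volume growth, since such a group contains $\Z^3$ with finite index. The choice $\ell\equiv1$ gives the graph distance on $\U$, and taking $\ell$ proportional to $1/c$ gives the resistance metric.
\end{rem}

\begin{rem}\label{rem:open}
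On $\Z^3$ one has $\kappa/L(1/\delta)\sim\delta^\beta$, so the convergence results of \cite{ACHS,HLS} are the case $G=\Z^3$. One expects that $L(R)\sim C_GR^\beta$ on every periodic network. We do not prove this: we show only that $R^{-\beta}L(R)$ is slowly varying. Removing that factor appears to require a rate of convergence for the trace, which the characterisation in \cite{CLS} does not supply.
\end{rem}

We do not transfer the one-point function estimates of \cite{LS1,HLS} to $G$. The proof instead has three parts. First, we obtain a priori bounds from properties of spanning trees that hold on every graph. Lengths are controlled by the height of the Aldous--Broder tree \cite{Aldous,Broder}, which is subadditive along the walk. Negative association then yields a Beurling-type estimate that holds simultaneously for all paths in $\U$. This takes the place of the hittability estimates of \cite{Kozma,SS}, and allows us to apply \cite{CLS} to identify the traces of the branches.

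Second, we run Wilson's algorithm \cite{Wilson} in two different orders. This shows that, in any subsequential limit, the lengths on the two sides of a branch point are conditionally independent given the traces. Branch points are dense, and it follows that length is a local function of the trace. (Conditional independence of small pieces is used for a similar purpose in \cite{GM}.) Third, we show that there is only one such function, up to a constant.

\subsection{The natural parametrisation}

The following statement about a single branch is proved along the way.

\begin{thm}\label{thm:lerw}
For every periodic network, parametrise $\gamma^0$ by length. As $\delta\to0$, the curve $t\mapsto\delta\gamma^0(tL(1/\delta)/\kappa)$ converges in distribution, locally uniformly, to $\hg$ in its natural parametrisation.
\end{thm}

By an \textbf{arc} we mean a compact, oriented simple curve, taken up to reparametrisation. A random non-atomic Radon measure $\nu$ on $\hg$ is called \textbf{local} if there is a translation invariant Borel function $\Phi$ on arcs such that, almost surely, $\nu(\zeta)=\Phi(\zeta)$ for every sub-arc $\zeta$ of $\hg$.

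\begin{thm}\label{thm:unique}
If $\nu$ is local and $\bE\,\nu(K)<\infty$ for all compact $K$, then $\nu=c\sigma$ almost surely, for some constant $c\geq0$.
\end{thm}

No covariance under dilations or rotations is assumed. For characterisations of the natural parametrisation in two dimensions, see \cite{LSh}. The proof of Theorem \ref{thm:unique} rests on Lawler's ratio limit theorem for two-sided LERW on $\Z^3$ \cite{Lawler}.

\subsection*{Organization of the paper}

Section \ref{sec:frame} sets out the topologies and the results that we quote. Section \ref{sec:length} bounds the lengths of loop-erased paths, and Section \ref{sec:tight} contains the estimates needed for tightness, together with the Beurling-type estimate. Subsequential limits of finite subtrees are constructed in Section \ref{sec:fdd}. Their length measures are identified in Section \ref{sec:ident}, where Theorem \ref{thm:unique} is proved. Section \ref{sec:proof} completes the proofs of Theorems \ref{thm:main} and \ref{thm:lerw}.

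\section{Topological framework and known results}\label{sec:frame}

\subsection{Topologies}

We use the topologies of \cite{BCK} and \cite[Section 2]{ACHS}. To compare two compact measured, rooted spatial trees, embed them isometrically in one metric space, and choose a correspondence between them that pairs the roots. Take the supremum, over corresponding points, of their distance in that space plus the distance between their images in $\R^3$, and add the Prohorov distance between the measures. The infimum over all choices is denoted by $\Delta_c$. The topology of Theorem \ref{thm:main} is given by the separable metric
\[
\Delta(T,T')=\int_0^\infty e^{-r}\big(1\wedge\Delta_c(T^{(r)},T'^{(r)})\big)\,dr,
\]
where $T^{(r)}$ is the closed ball of radius $r$ about the root.

Suppose that $T$ is a subtree of a compact tree $T'$ and contains its root. Suppose that every point of $T'$ is joined to $T$ by an arc of length and Euclidean diameter at most $\eps$, and that the two measures have mass at most $M$ and Prohorov distance at most $\eps$. Then
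\begin{equation}\label{eq:subtree}
\Delta(T,T')\leq(3+2M)\eps .
\end{equation}
Indeed, restricting to radius $r$ increases the Prohorov distance by at most the masses at distances in $(r,r+\eps]$ from the root, and the integral of these over $r$ is at most $2M\eps$. Similarly, convergence in $\Delta_c$ implies convergence in $\Delta$.

Let $\mathbb S^3=\R^3\cup\{\infty\}$. The \textbf{path ensemble} of an embedded tree is the closure of the set of triples consisting of two points of the tree and the path between them, viewed in $\mathbb S^3$. Path ensembles are compared in the Hausdorff metric.

\subsection{Random walks and spanning trees}

Constants may depend on $G$, and $r_0$ denotes a large constant. Let $S$ be the random walk on $G$. We make it lazy by adding self-loops, which changes neither $\U$ nor the LERW. It satisfies Gaussian heat kernel bounds and the Harnack inequality \cite{Delmotte}, as well as the local central limit theorem \cite{KS}. Its scaling limit is a Brownian motion $W$. The Green function satisfies $g(x,y)\leq C/(1+|x-y|)$. For $\rho\geq r_0$, the Green function of the walk killed on leaving $B(z,3\rho)$ is at least $c/\rho$ on $B(z,2\rho)^2$. The last-exit decomposition therefore gives the following.
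\begin{enumerate}[label=(R\arabic*),nosep]
\item\label{R1} From distance at least $d$, the walk hits a set $\xi$ with probability at most $C\Capa(\xi)/d$. A ball of radius $s\geq1$ has capacity at most $Cs$.
\item\label{R2} If $\xi\cup\{x\}\subset B(z,2\rho)$, the walk from $x$ hits $\xi$ before leaving $B(z,3\rho)$ with probability at least $c\Capa(\xi)/\rho$.
\end{enumerate}

For $A\subset V$, let $\U_A$ be the spanning forest wired at $A\cup\{\infty\}$, so that $\U_\emptyset=\U$. It is generated by Wilson's algorithm, with the starting points taken in any order. We use two consequences of the theorem of Feder and Mihail \cite{FM}; see \cite[Sections 4.2 and 10.1]{LP}.
\begin{enumerate}[label=(U\arabic*),nosep]
\item\label{U1} Consider events for $\U_A$ that depend on disjoint finite sets of edges, and are all increasing or all decreasing. The probability of their intersection is at most the product of their probabilities.
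\item\label{U2} If $A\subset A'$, then $\U_A$ stochastically dominates $\U_{A'}$ on the edges with no endpoint in $A'$.
\end{enumerate}

Finally, let $D\subset V$ be finite, and let $S$ be stopped on leaving $D$. For a self-avoiding path $\eta$ from $S(0)$ to $V\setminus D$,
\begin{equation}\label{eq:gibbs}
\bP(\LE(S)=\eta)=p(\eta)\,e^{m_D(\eta)} .
\end{equation}
Here $p(\eta)$ is the product of the transition probabilities along $\eta$, and $m_D(\eta)$ is the loop measure of the loops in $D$ that meet $\eta$; see \cite[Chapter 9]{LL}. We write $m_D(K,F)$ for the measure of the loops in $D$ that meet both $K$ and $F$. The same notation is used for Brownian loops.

\subsection{Results for the cubic lattice}\label{sec:inputs}

We quote four results.

\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} \cite[Theorem 1.1 and Proposition 4.1]{ACHS}. On $\Z^3$, the tree $(\U,\delta^\beta d_\U,\delta^3\mu_\U,\delta\phi_\U,\rho_\U)$ converges to $\underline\T$ along $\delta=2^{-n}$, in both topologies. The variables $R^{-\beta}\max_{v\in B(R)}d_\U(0,v)$, $R\geq1$, are tight.

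\item\label{I2} \cite[Theorems 1.1 and 1.8]{HLS}; see also \cite{LS,SS}. On $\Z^3$, the curve $t\mapsto\delta\gamma^0(\delta^{-\beta}t)$ converges in distribution, locally uniformly as $\delta\to0$, to a transient simple curve $\hg$. The image $\sigma$ of Lebesgue measure under $\hg$ is a constant multiple of the $\beta$-dimensional Minkowski content measure, and so is a function of the trace. (The last assertion is stated there for LERW in a ball. It extends to $\hg$ by transience.)

\item\label{I3} \cite[Theorem 1.2 with $\lambda=1$, and Section 2.4]{CLS}. Let $D\ni0$ be a bounded, connected Lipschitz domain. There is a unique law on compact connected sets $K\subset\overline D$ that contain $0$ and meet $\partial D$ in one point, such that
\begin{equation}\label{eq:recovery}
\bE\big[\mathbf 1_{\{K\cap F=\emptyset\}}e^{-m_D(K,F)}\big]=\bP(W\text{ avoids }F\text{ until it leaves }D)
\end{equation}
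for all compact $F\subset D$. It is the scaling limit of LERW on $\Z^3$ in $D$, and under it $K$ is a simple arc from $0$ to $\partial D$.

\item\label{I4} \cite[Theorem 1]{Lawler}. For $k\geq1$, let $\mathcal A_k$ be the set of self-avoiding paths in $\Z^3$ through $0$ whose two endpoints, and no other vertices, lie outside $B(e^k)$. There are probability measures $p_k$ on $\mathcal A_k$ and a constant $\alpha>0$ with the following property. Let $n>k$, let $A\supset B(e^{n+1})\cap\Z^3$ be finite, with $A$ and $\Z^3\setminus A$ connected, and let $x,y\in\partial A$. Give the self-avoiding paths $\eta$ from $x$ to $y$ in $A$ that visit $0$ probabilities proportional to $p(\eta)e^{m_A(\eta)}$. Then $\eta$ contains a given $\eta'\in\mathcal A_k$ with probability $p_k(\eta')(1+O(e^{\alpha(k-n)}))$, uniformly in all parameters.
\end{enumerate}

By \ref{I2}, dilating space by $R$ and mass by $R^\beta$ preserves the law of $(\hg,\sigma)$. Hence $\bE\,\sigma(B(R))=\kappa R^\beta$, and each sphere about $0$ is almost surely $\sigma$-null. Finiteness of $\kappa$ follows from Lemma \ref{lem:height} below.

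\section{Lengths of loop-erased random walks}\label{sec:length}

The \textbf{first-entry tree} of a finite path $w$ is rooted at $w(0)$, and consists of the edges by which $w$ enters its other vertices for the first time. Let $H(w)$ be its height, measured with the lengths $\ell$. The \textbf{last-exit tree} of $w$ is the first-entry tree of the reversed path, and we write $\check H(w)$ for its height. The function $t\mapsto H(w[0,t])$ is non-decreasing, with increments at most $1$, and
\begin{equation}\label{eq:subadd}
H(w[r,t])\leq H(w[r,s])+H(w[s,t]),\qquad r\leq s\leq t .
\end{equation}
This holds because the route from a vertex to the root follows the tree of $w[s,t]$ until it meets $w[r,s]$, and then follows the tree of $w[r,s]$. By reversal, $\check H$ also satisfies \eqref{eq:subadd}.

Each edge of $\LE(w)$ is the step $(w(j-1),w(j))$ by which $w$ leaves some vertex for the last time. We call $j$ the \textbf{label} of that edge. The edges with labels in $(s,t]$ form a path directed towards the root in the last-exit tree of $w[s,t]$. Thus
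\begin{equation}\label{eq:label}
\text{the edges of $\LE(w)$ with labels in $(s,t]$ have total length at most }\check H(w[s,t]).
\end{equation}

Our provisional unit of length is
\[
h(n):=\min\big\{b\in\mathbb N:\ \bP^x(H(S[0,n])\geq b)\leq\tfrac12\text{ for all }x\in V\big\},
\]
with $h(t):=h(\lceil t\rceil)$ for real $t$. It is non-decreasing, and $h(n)\geq c\sqrt n$ by the invariance principle.

\begin{lem}\label{lem:height}
Let $p\geq1$. The following hold uniformly in the starting point $x$.
\begin{enumerate}[label=(\alph*),nosep]
\item $\|H(S[0,n])\|_p+\|\check H(S[0,n])\|_p\leq C_ph(n)$.
\item $\big\|\,|\gamma^x\cap B(z,\rho)|\,\big\|_p\leq C_ph(\rho^2)$ for all $z\in\R^3$ and $\rho\geq r_0$.
\item With probability at least $1/4$, two vertices of $B(C\sqrt n)$ are at $d_\U$-distance at least $h(n)-1$.
\item On $\Z^3$, $h(n)\leq Cn^{\beta/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
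(a) Cut the walk into pieces, ending each piece when the height of its own first-entry tree reaches $h(n)$. A piece has height at most $2h(n)$. Given the past, it is completed within $n$ steps with probability at most $1/2$. So \eqref{eq:subadd} gives $\bP^x(H(S[0,n])\geq2kh(n))\leq2^{-k}$. Now start the walk in a fundamental domain, at a vertex chosen proportionally to its total conductance. Then $S[0,n]$ and its reversal have the same law modulo $\Gamma$, and the bound for $\check H$ follows.

(b) Put $n=\lceil\rho^2\rceil$. Let $T_1$ be the time of the first visit to $B(z,\rho)$, and $T_{j+1}$ that of the first visit at or after time $T_j+n$. By the Gaussian bounds and \ref{R1}, $\bP(T_j<\infty)\leq(1-c)^{j-1}$. An edge of $\gamma^x=\LE(S)$ that starts in the ball has its label in some $(T_j,T_j+n]$. The claim follows from \eqref{eq:label}, part (a), the strong Markov property and Minkowski's inequality.

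(c) Some $x$ in a fundamental domain satisfies $\bP^x(H(S[0,n])\geq h(n)-1)>1/2$. For large $C$, the walk stays in $B(C\sqrt n)$ up to time $n$ with probability at least $3/4$. Apply the Aldous--Broder algorithm \cite{Aldous,Broder} from $x$ in a large wired box. On the last event, the first-entry tree of $S[0,n]$ is contained in the spanning tree that it produces. Containing a path of a given length inside $B(C\sqrt n)$ is a cylinder event, so we may let the box increase to $G$.

(d) Compare (c) with \ref{I1}.
\end{proof}

Call a sequence $\delta_n\to0$ \textbf{tame} if, for some constant $C$,
\begin{equation}\label{eq:tame}
h(t)\leq C(t\delta_n^2)^{1/4}\,h(\delta_n^{-2})\qquad\text{for all $n$ and }1\leq t\leq\delta_n^{-2}.
\end{equation}
Call an integer $N$ a \textbf{record} if $h(N)N^{-1/4}\geq h(m)m^{-1/4}$ for all $m\leq N$. There are infinitely many records, because $h(N)\geq c\sqrt N$, and the corresponding meshes $N^{-1/2}$ form a tame sequence. Proposition \ref{prop:norm} will show that every sequence is tame. Until then, in \textbf{rescaled units} space is multiplied by $\delta$, time by $\delta^2$ and length by $1/h(\delta^{-2})$.

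\begin{lem}\label{lem:modulus}
In rescaled units, let $\Omega(\theta,T)$ be the maximum of $\check H(S[s,t])$ over $0\leq s\leq t\leq T$ with $t-s\leq\theta$. Along a tame sequence, $\bE\,\Omega(\theta,T)\leq C(T\theta)^{1/8}$ whenever $\delta^2\leq\theta\leq1\leq T$.
\end{lem}

\begin{proof}
Write $N=\delta^{-2}$. An integer interval is a union of dyadic blocks, at most two of each size. By \eqref{eq:subadd}, Lemma \ref{lem:height}(a) with $p=8$, and \eqref{eq:tame}, the expectation is at most $C\sum_{2^j\leq\theta N}(TN/2^j)^{1/8}(2^j/N)^{1/4}$.
\end{proof}

\section{Estimates sufficient for tightness}\label{sec:tight}

\subsection{Approximation by nets}

The first lemma uses the exchange argument of Lyons, Peres and Schramm \cite{LPS}.

\begin{lem}\label{lem:local}
There are constants $K_0\geq10$ and $c>0$ such that the following holds for $r\geq r_0$. Let $x,x',y$ be vertices with $|x'-y|\leq r$ and $\big||x-y|-K_0r\big|\leq r$, and put $Q=B(y,3K_0r)$. Let $S$ start at $y$, be killed on leaving $Q$, and be independent of $\U_{V\setminus Q}$. With probability at least $c$, the forest $\U_{V\setminus Q}$ contains a path inside $Q$ from $x$ to $x'$ that meets $S$.
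\end{lem}

\begin{proof}
Let $X$ be an independent walk from $x$, killed on leaving $Q$, and put $\eta=\LE(X)$. Let $N$ be the number of pairs $(m,n)$ with $X(m)=S(n)$. The Green function bounds give $\bE N\geq cK_0r$ and $\bE N^2\leq C(K_0r)^2$, with constants that do not depend on $K_0$.

For such a pair, let $i$ and $j$ be the first indices of $\LE(X[0,m])$ that are visited by $S$ from time $n$ onwards and by $X$ from time $m$ onwards, respectively. If $i\leq j$, then $S$ meets $\eta$. Given the two pasts, the two continuations are independent and identically distributed, so $i\leq j$ has conditional probability at least $1/2$. The second moment method, applied to the number of pairs with $i\leq j$, gives $\bE u\geq c_1$, where $u:=\bP(S\text{ meets }\eta\mid\eta)$ and $c_1$ does not depend on $K_0$. By \ref{R1}, we may fix $K_0$ so that $\eta$ meets $B(y,4r)$ with probability at most $c_1/2$.

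Start Wilson's algorithm with $\eta$, and continue with a walk from $x'$. Suppose that $\eta$ avoids $B(y,4r)$. By the Harnack inequality, the hitting distribution of $\eta$ from $x'$ is at least a constant times that from $y$. Hence, with conditional probability at least $cu^2/2$, both walks hit $\eta$, and $S$ does so no further along $\eta$ than the walk from $x'$. In that case $S$ meets the path from $x$ to $x'$. Jensen's inequality completes the proof.
\end{proof}

\begin{lem}\label{lem:connect}
Let $r\geq r_0$, $K\geq1$ and $y\in V$. Let $X\subset V$ be such that every point of $B(y,Kr)$ is within distance $r$ of $X$. With probability at least $1-Ce^{-cK}$, some path of $\U$ inside $B(y,Kr)$ joins $y$ to $X$.
\end{lem}

\begin{proof}
Put $D=B(y,Kr)$. The event is increasing, so by \ref{U2} we may replace $\U$ by $\U_{V\setminus D}$. Let $F$ be the union of the paths in this forest from $X\cap D$ to $V\setminus D$. By Wilson's algorithm, it is enough to bound the probability that an independent walk $S$ from $y$ leaves $D$ before it hits $F$.

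Let $T_i$ be the exit time of $S$ from $B(y,10iK_0r)$, for $1\leq i\leq M:=\lfloor K/(10K_0)\rfloor-1$. The balls $Q_i=B(S(T_i),3K_0r)$ are disjoint and contained in $D$. Choose $x_i,x_i'\in X$ as in Lemma \ref{lem:local}, with $S(T_i)$ in place of $y$. Let $E_i$ be the event that the forest contains a path inside $Q_i$ from $x_i$ to $x_i'$ that meets the part of $S$ between $T_i$ and its next exit from $Q_i$. Such a path is contained in $F$, so it suffices that some $E_i$ occurs.

Given $S$, the events $E_i$ are increasing and depend on disjoint sets of edges. By \ref{U1} and \ref{U2}, the conditional probability that none occurs is at most $\prod_i(1-\pi_i)$, where $\pi_i$ is the conditional probability of $E_i$ for $\U_{V\setminus Q_i}$. The variable $\pi_i$ is determined by $S[0,T_{i+1}]$, and its conditional mean given $S[0,T_i]$ is at least $c$ by Lemma \ref{lem:local}. So the product has mean at most $(1-c)^M$.
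\end{proof}

We now chain over finer and finer nets, as in \cite{Schramm,ACHS}. In rescaled units, let $X_k=X_k(R)$ consist of a nearest point of $\delta\Gamma$ to each point of $2^{-k}\Z^3\cap B(R+3)$.

\begin{prop}\label{prop:net}
Let $R\geq1$ and $\eps>0$. For every sufficiently large $k$, the following holds in rescaled units, for all small $\delta$, with probability at least $1-\eps$. Every vertex of $B(R)$ is joined in $\U$ to a point of $X_k$ by a path of diameter at most $\eps$. Along a tame sequence, these paths may also be required to have length at most $\eps$.
\end{prop}

\begin{proof}
Let $J$ be the largest integer with $2^{-J}\geq r_0\delta$, and redefine $X_{J+1}$ to be the set of all vertices in $B(R+3)$. Then $|X_j|\leq C2^{3j}$ for $j\leq J+1$. For $k\leq j\leq J$, apply Lemma \ref{lem:connect} with $r=2^{-j}$ and $K=2^{j/2}$. Outside an event of probability at most $C\sum_{j\geq k}2^{3j}\exp(-c2^{j/2})$, each $y\in X_{j+1}\cap B(R+1)$ is joined to some $x\in X_j$ inside $B(y,2^{-j/2})$, for all these $j$. Following such paths from a vertex of $B(R)$, we reach $X_k$ while staying within distance $C2^{-k/2}$.

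The path from $y$ to $x$ is contained in $\gamma^y\cup\gamma^x$. Its length is therefore at most $2M_j$, where
\[
M_j:=\max_{x\in X_j\cup X_{j+1}}|\gamma^x\cap B(x,2^{1-j/2})| .
\]
Lemma \ref{lem:height}(b) with $p=24$ and \eqref{eq:tame} give $\bE M_j\leq C2^{j/8}2^{-j/4}$. Sum over $j\geq k$ and use Markov's inequality.
\end{proof}

\begin{cor}\label{cor:far}
Let $r,\eps>0$. For every sufficiently large $R$, the following holds in rescaled units, for all small $\delta$, with probability at least $1-\eps$. No path $\gamma^v$ with $v\notin B(R)$ meets $B(r)$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:net} at mesh $\delta/R$. This gives a set $X$, of cardinality bounded independently of $R$, such that with probability at least $1-\eps/2$ every vertex of $B(2R)$ is joined to $X$ by a path of diameter at most $R/4$. If some $\gamma^v$ with $v\notin B(R)$ meets $B(r)$, then we may take $v\in B(2R)$. For $R>2r$, it follows that some $\gamma^x$ with $x\in X\setminus B(R/2)$ meets $B(r)$. By \ref{R1}, this has probability at most $C|X|r/R$.
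\end{proof}

\subsection{Capacity and hittability}

The next two results are in lattice units.

\begin{lem}\label{lem:cap}
For each $\eps>0$ there is $b>0$ such that, for all $z$ and $r\geq1$, the following has probability at most $\eps$: the tree $\U$ contains a path inside $B(z,r)$ with diameter at least $r/4$ and capacity less than $br$.
\end{lem}

\begin{proof}
Non-empty sets have capacity bounded below, so we may assume that $r$ is large. By Proposition \ref{prop:net} and periodicity, there is a set $X$ of at most $C(\eps)$ vertices, at mutual distances at least $c(\eps)r$, for which the following event $E$ has probability at least $1-\eps/2$: every vertex of $B(z,r)$ is joined to $X$ by a path of diameter at most $r/200$.

Call a path \emph{thin} if it lies in $B(z,r)$, has diameter at least $r/20$, and has capacity less than $br$. A path as in the statement has a sub-path of diameter at least $r/8$ that is directed towards infinity. On $E$, consider the point $x\in X$ joined to the start of this sub-path. Then $\gamma^x$ has a thin sub-path. For each $x$ with this property, select one thin sub-path $\xi_x$ as a function of $\gamma^x$.

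Take a vertex $v\in\xi_x$ at distance at least $r/100$ from both ends of $\xi_x$. On $E$, it is joined to some $x'\in X$ by a path of diameter at most $r/200$. This path contains neither end of $\xi_x$. Hence $x'\neq x$, and $\gamma^{x'}$ first meets $\gamma^x$ in $\xi_x$.

Fix $x\neq x'$ and $\theta>0$. By \ref{R1}, $\gamma^x$ comes within distance $\theta r$ of $x'$ with probability at most $C(\eps)\theta$. If it does not, then by Wilson's algorithm and \ref{R1}, $\gamma^{x'}$ first meets it in $\xi_x$ with conditional probability at most $Cb/\theta$. Sum over the pairs $(x,x')$, and choose first $\theta$ and then $b$ small.
\end{proof}

\begin{prop}[Beurling-type estimate]\label{prop:beurling}
There are $C,a>0$ such that, for all $A\subset V$, $z\in\R^3$ and $r_0\leq s\leq r$, the following holds with probability at least $1-C(s/r)^4$. Let $\zeta$ be any path of $\U_A$ that avoids $A$ and runs from $B(z,s)$ to the complement of $B(z,r)$. Then, for every vertex $y\in B(z,s)$,
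\[
\bP^y\big(S\text{ leaves }B(z,r)\text{ before it hits }\zeta\big)\leq C(s/r)^{a}.
\]
\end{prop}

\begin{proof}
The existence of a path that violates the bound is an increasing event. By \ref{U2}, we may therefore take $A=\emptyset$. Consider the annuli $B(z,2^{k+1})\setminus B(z,2^k)$ with $s\leq2^k\leq r/4$. There are $M=\log_2(r/s)+O(1)$ of them. Call the $k$th annulus \emph{bad} if it contains a path of $\U$ with diameter at least $2^{k-1}$ and capacity less than $b2^k$. By Lemma \ref{lem:cap}, we may fix $b$ so that each is bad with probability at most $2^{-10}$.

These events are increasing and depend on disjoint sets of edges. By \ref{U1}, the probability that at least half of the annuli are bad is at most $2^M2^{-5M}$. Otherwise there are at least $M/6$ annuli that are not bad, with indices differing by at least three. The path $\zeta$ crosses each of them. By \ref{R2} and the strong Markov property, the walk has conditional probability at least $cb$ of hitting $\zeta$ at each of these scales.
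\end{proof}

Return to rescaled units, and write $\tau_A$ for the hitting time of $A$. A sequence of random sets $A_n\subset\delta_nV$ is \textbf{hittable} if, for all $R,t,\eps>0$,
\[
\lim_{s\to0}\limsup_{n\to\infty}\bP\Big(\sup_{y\in B(R),\ \dist(y,A_n)\leq s}\bP^y(\tau_{A_n}>t)>\eps\Big)=0 .
\]
Finite unions of hittable sequences are hittable. The vertices outside a fixed Lipschitz domain form a hittable sequence, by the exterior cone condition.

\begin{cor}\label{cor:hittable}
Let $A_n$ be arbitrary random sets, and let $\zeta_n$ be any path in $\U_{A_n}$ that meets $A_n$ at most in its last vertex. If the reciprocals of the diameters of the $\zeta_n$ are tight, then $(\zeta_n)$ is hittable.
\end{cor}

\begin{proof}
Cover $B(R)$ by $O(s^{-3})$ balls of radius $s$. Apply Proposition \ref{prop:beurling} around each centre, with inner radius $2s$ and a small fixed outer radius.
\end{proof}

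If a hittable sequence converges in distribution to a closed set $A$, locally in the Hausdorff sense, then $A$ is almost surely \textbf{regular}. By this we mean that $\bP^y(W\text{ hits }A\text{ by time }t)\to1$ as $\dist(y,A)\to0$, locally uniformly, for each $t>0$. This follows from the invariance principle, since hitting a closed set by time $t$ is a closed condition.

\section{Convergence of finite-dimensional distributions}\label{sec:fdd}

Throughout Sections \ref{sec:fdd}, \ref{sec:meas} and \ref{sec:locality}, we fix a tame sequence $\delta_n$ and use rescaled units.

\subsection{Limits of loop-erasures}

Let $S_n$ be the rescaled walk from $0$. For $q\in(0,\infty]$, consider the edges of $\LE(S_n[0,q])$ with labels at most $t$. Let $\omega_n^q(t)$ be the endpoint of the path that they form, and let $\Lambda_n^q(t)$ be its length. The following properties hold for all $q$, up to errors of one step.
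\begin{enumerate}[label=(P\arabic*),nosep]
\item\label{P1} On an interval $[s,t]\subset[0,T]$, the oscillation of $\omega_n^q$ is at most that of $S_n$, and the increment of $\Lambda^q_n$ is at most $\Omega(t-s,T)$.
\item\label{P2} The functions $\omega_n^q$ and $\Lambda_n^q$ move only at times when $\omega_n^q=S_n$.
\item\label{P3} If $t\leq q\leq q'$ and $S_n[q,q']\cap S_n[0,t]=\emptyset$, then $(\omega_n^q,\Lambda_n^q)=(\omega_n^{q'},\Lambda_n^{q'})$ on $[0,t]$.
\end{enumerate}
By \ref{P1} and Lemma \ref{lem:modulus}, we may pass to a subsequence along which
\[
\big(S_n,(\omega_n^q,\Lambda_n^q)_{q\in\Q_+}\big)\longrightarrow Z=\big(W,(\omega^q,\Lambda^q)_{q\in\Q_+}\big)
\]
in distribution, each coordinate converging locally uniformly. The limit inherits \ref{P2} and \ref{P3}, and its coordinates have a common modulus of continuity on bounded intervals. We keep this subsequence fixed.

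Let $A\not\ni0$ be a closed set, let $\tau\in(0,\infty]$ be its hitting time by $W$, and let $t<\tau$. For $q<\tau$ close enough to $\tau$, the sets $W[q,\tau]$ and $W[0,t]$ are disjoint. If $\tau<\infty$, this is because $W(\tau)\in A$, and otherwise it follows from transience. By \ref{P3}, $(\omega^q(t),\Lambda^q(t))$ is therefore eventually constant as $q\uparrow\tau$. Call its eventual value $(\omega^A(t),\Lambda^A(t))$. If $\tau<\infty$, extend this function continuously to $\tau$, and keep it constant afterwards.

Let $\nu^A$ be the image of $d\Lambda^A$ under $\omega^A$. Brownian motion in $\R^3$ has no triple points \cite{DEKT}. As $\Lambda^A$ is continuous, \ref{P2} shows that $\nu^A$ has no atoms. We call $(\omega^A,\nu^A)$ the \textbf{branch} from $0$ to $A$ driven by $Z$. The branch from $x$ to $A$ is obtained by translating the branch from $0$ to $A-x$.

\begin{lem}\label{lem:branch}
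Let $(A_n)$ be hittable and independent of $S_n$. Suppose that $A_n\to A$ in distribution, where $0\notin A$ almost surely, and put $\tau_n=\tau_{A_n}$. Then $(A_n,\omega_n^{\tau_n},\Lambda_n^{\tau_n})\to(A,\omega^A,\Lambda^A)$ in distribution, with $Z$ independent of $A$.
\end{lem}

\begin{proof}
Take a coupling in which the sets and the variables approximating $Z$ converge almost surely. Since $A$ is closed, $\liminf\tau_n\geq\tau$. If $\tau<\infty$, then for each $s>0$ the walk comes within distance $s$ of $A_n$ by time $\tau+o(1)$. Hittability and the strong Markov property then give $\tau_n\to\tau$ in probability.

Given $t<\tau$, choose $q$ as in the construction above. With high probability $S_n[q,\tau_n]$ avoids $S_n[0,t]$; when $\tau=\infty$, we take $q$ large and use transience. So \ref{P3} gives convergence on $[0,t]$. If $\tau<\infty$, the remaining part is controlled by \ref{P1} as $t\uparrow\tau$.
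\end{proof}

By transience, the traces also converge in $\mathbb S^3$, and the length measures converge vaguely.

\subsection{Identification of the trace}

The passage from the discrete to the continuous recovery identity below follows the scheme of \cite{SS,CLS}.

\begin{prop}\label{prop:trace}
For every closed $A\not\ni0$, the curve $\omega^A$ is almost surely simple up to reparametrisation. Its law, up to reparametrisation, depends neither on $G$ nor on the sequence. For $A=\emptyset$, it is the law of $\hg$.
\end{prop}

\begin{proof}
\emph{Step 1: the trace in a Lipschitz domain.} Let $A=D^c$, with $D$ as in \ref{I3}. Let $K_n$ be the trace of LERW in $D$, and $K$ that of $\omega^A$. By Lemma \ref{lem:branch}, we may assume that $K_n\to K$ almost surely. The set $K$ is compact and connected, contains $0$, and meets $\partial D$ only at the exit point of $W$. We verify \eqref{eq:recovery}.

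For compact $F\subset D$, let $\Theta(F)$ be the random variable on the left of \eqref{eq:recovery}, and let $\Theta_n(F)$ be its discrete analogue. Comparing \eqref{eq:gibbs} in $D$ and in $D\setminus F$ gives
\[
\bE\,\Theta_n(F)=\bP(S_n\text{ avoids }F\text{ until it leaves }D).
\]
Write $F_s$ for the closed $s$-neighbourhood of $F$. We claim that, for small $s$,
\begin{equation}\label{eq:sandwich}
\Theta(F_{2s})-o(1)\leq\Theta_n(F_s)\leq\Theta(F)+o(1)\qquad\text{in probability.}
\end{equation}

The discrete loop measure is $\sum_z\sum_kk^{-1}p_k(z,z)\bP^k_{z,z}$, where $\bP^k_{z,z}$ is the law of a $k$-step bridge. By the local limit theorem and the Gaussian bounds, its restriction to roots in $D$ and rescaled durations in a compact subset of $(0,\infty)$ converges weakly to the corresponding Brownian measure. The Gaussian bounds also show that, among loops of diameter at least $s/2$, those of very short or very long duration have uniformly small mass.

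Suppose that $K\cap F_{2s}=\emptyset$. A limit of loops in $D$ that meet $K_n$ and $F_s$ is a loop in $\overline D$ that meets $K$ and $F_{2s}$. Almost every Brownian loop in $\overline D$ lies in $D$. Hence $\limsup m_D(K_n,F_s)\leq m_D(K,F_{2s})$, which gives the first inequality in \eqref{eq:sandwich}.

For the second inequality, note that $\Theta_n(F_s)$ is eventually zero if $K$ meets $F$. Otherwise, consider a Brownian bridge of duration $t$ that stays in $D$ and meets both $K$ and $F$. Almost surely, it meets $K$ before time $t$. The approximating discrete bridges stay in $D$, meet $F_s$, and come within distance $o(1)$ of $K_n$. On $[0,t-\theta]$, a discrete bridge has bounded density with respect to the walk, for each $\theta>0$. Since $(K_n)$ is hittable by Corollary \ref{cor:hittable}, the discrete bridges meet $K_n$ with probability tending to one. Integrating over the root and the duration gives $m_D(K_n,F_s)\geq m_D(K,F)-o(1)$ in probability. This proves \eqref{eq:sandwich}.

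Taking expectations, we obtain
\[
\bE\,\Theta(F_{2s})\leq\bP(W\text{ avoids }F),\qquad\bP(W\text{ avoids }F_{2s})\leq\bE\,\Theta(F),
\]
where $W$ is stopped on leaving $D$. Letting $s\downarrow0$ yields \eqref{eq:recovery}. So $K$ has the law in \ref{I3}, and is a simple arc.

\emph{Step 2: the order of traversal.} The curve $\omega^A$ runs from one end of $K$ to the other. If it did not do so monotonically, it would visit some point during three distinct maximal intervals of constancy, possibly of length zero. By \ref{P2}, $W=\omega^A$ at the right endpoint of each of these intervals. Then $W$ would have a triple point, which is impossible.

\emph{Step 3: general sets.} Exhaust the component of $0$ in $A^c$ by bounded, connected, smooth domains $D_j$. Their exit times increase to $\tau$. For each $t<\tau$, \ref{P3} shows that $\omega^{D_j^c}=\omega^A$ on $[0,t]$ for all large $j$. Together with \ref{P1}, this gives $\omega^{D_j^c}\to\omega^A$, which determines the law of $\omega^A$. It also shows that $\omega^A$ is simple, since its final point, if it has one, is its only point in $A$. For the last assertion, take $G=\Z^3$ and use \ref{I2}.
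\end{proof}

\subsection{Wilson's algorithm in the limit}

From now on, we forget the time parametrisation inherited from $W$. A branch is then an oriented simple curve together with a non-atomic measure.

\begin{prop}\label{prop:wilson}
Let $(A_n)$ be hittable, with $A_n\to A$ in distribution; the sets may be empty. Let $x_1,\dots,x_k$ be distinct points that almost surely lie outside $A$, and let $x_i^n\in\delta_n\Gamma$ converge to $x_i$. Then the paths in $\U_{A_n}$ from the $x_i^n$ to $A_n\cup\{\infty\}$ converge in distribution, jointly with $A_n$, their length measures and their merging points.

The limit is generated by taking the points in any order and, for each in turn, adding the branch to the union of $A$ and the earlier branches, driven by an independent copy of $Z$. If $A=\emptyset$, every branch after the first is finite.
\end{prop}

\begin{proof}
Use Wilson's algorithm and induction. By Corollary \ref{cor:hittable}, the union of $A_n$ and the earlier branches is hittable. Its limit almost surely misses the next starting point, because Brownian motion does not hit a given point. Lemma \ref{lem:branch} and $\Gamma$-invariance therefore give convergence of the next branch and of its endpoint.

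The limiting branch meets the earlier ones at most in this endpoint. Almost surely, that point is not one of their finitely many endpoints. The earlier branches are simple and their measures have no atoms, so the continuation of the new path along them also converges, together with its measure. The discrete law does not depend on the order of the points, and hence neither does the limit. The final assertion follows from Proposition \ref{prop:beurling}, applied with $s$ fixed and $r\to\infty$.
\end{proof}

For $A=\emptyset$, write $(\hg^x,\nu^x)$ for the limiting path from $x$ and its measure, and $(\hg,\nu)=(\hg^0,\nu^0)$. By Proposition \ref{prop:trace}, the joint law of the curves $\hg^x$ is universal. It remains to identify the measures.

\section{Identification of the length measure}\label{sec:ident}

\subsection{Length is determined by the trace}\label{sec:meas}

Let $A^{y,\rho}$ be the curve $\hg^y$ stopped when it first leaves $B(y,\rho)$. The exit time is monotone in $\rho$. So, for all but countably many $\rho$, the arc $A^{y,\rho}$ is the limit of its discrete counterparts, which are hittable by Corollary \ref{cor:hittable}. We restrict $\rho$ to a sequence of such radii that tends to zero.

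\begin{lem}\label{lem:meas}
Let $v\neq0$, and let $(\omega,\lambda)$ be the branch from $v$ to $A=A^{0,\rho}$, driven by an independent copy of $Z$. There is a Borel function $\psi_{v,\rho}$ such that $\lambda=\psi_{v,\rho}(A,\omega)$ almost surely.
\end{lem}

\begin{proof}
Let $\Psi$ be the conditional law of $\lambda$ given $(A,\omega)$. Say that $b\in\omega$ is a \emph{splitting point} if, under $\Psi$, the restrictions of $\lambda$ to the parts of $\omega$ before and after $b$ are independent.

Fix $y\notin\{0,v\}$, and apply Proposition \ref{prop:wilson} to $A$ and the points $v,y$. First take them in that order. Let $\eta$ be the curve from $y$ to $A\cup\omega$, and let $E$ be the event that it ends at a point $b\in\omega\setminus A$. The curve $\eta$ is a function of $A\cup\omega$ and an independent copy of $Z$. Hence the conditional law of $\lambda$ given $(A,\omega,\eta)$ is still $\Psi$.

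Now take the points in the other order. Let $(\omega',\lambda')$ be the branch from $y$ to $A$, and $(\eta',\lambda'')$ the branch from $v$ to $A\cup\omega'$. Given $(A,\omega')$, the pair $(\eta',\lambda'')$ is independent of $\lambda'$. So $\lambda'$ and $\lambda''$ are conditionally independent given $(A,\omega',\eta')$. The triples $(A,\omega',\eta')$ and $(A,\omega,\eta)$ encode the same two paths, and they determine $E$. On $E$, the restriction of $\lambda$ before $b$ is $\lambda''$, while its restriction after $b$ is a restriction of $\lambda'$. Comparing the two orders shows that, almost surely on $E$, the point $b$ is a splitting point.

Let $y$ range over a countable dense set. The curve $\omega$ is regular, so the branch from a point close to $z\in\omega\setminus A$ ends close to $z$ with positive probability. Thus splitting points are almost surely dense in $\omega$. They form a closed set, because $\lambda$ has no atoms, and so every point is a splitting point.

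Parametrise $\omega$ as a function of its trace. Under $\Psi$, the process $t\mapsto\lambda(\omega[0,t])$ is continuous and has independent increments. By L\'evy's theorem \cite[Theorem 13.4]{Kall}, it is Gaussian. Being non-negative, it is deterministic.
\end{proof}

\subsection{Length is local}\label{sec:locality}

\begin{prop}\label{prop:locality}
The measure $\nu$ is local.
\end{prop}

\begin{proof}
Let $y\in\R^3$, $v\in\Q^3\setminus\{0\}$ and $x=y+v$. Generate $\hg^y$ first, and then the branch $(\omega,\lambda)$ from $x$ to $\hg^y$. If this branch ends on $A^{y,\rho}$, then it is also the branch from $x$ to $A^{y,\rho}$ driven by the same copy of $Z$. On that event, Lemma \ref{lem:meas} gives, for every Borel set $I$,
\begin{equation}\label{eq:psi}
\lambda(I)=\psi_{v,\rho}(A^{y,\rho}-y,\ \omega-y)(I-y).
\end{equation}
This is an almost sure statement about the paths from $x$ and $y$ and their measures. It therefore remains true when the points are taken in the order $0,y,x$. We use this order to recover $\nu$ from the curve.

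Let $\zeta$ be any arc, and let $\theta>3\rho$. Given $(y,v)$ and two independent copies $Z',Z''$ of $Z$, perform the following experiment. Let $\eta'$ be the curve from $y$ to $\zeta$ driven by $Z'$, and let $\eta''$ be the curve from $x$ to $\zeta\cup\eta'$ driven by $Z''$. The experiment is \emph{successful} if all of the following hold:
\begin{itemize}[nosep]
\item both driving Brownian motions reach their targets before moving distance $\rho$;
\item $\eta''$ ends at a point $a\in\zeta$ that strictly precedes the endpoint $b\in\zeta$ of $\eta'$;
\item $a$ and $b$ are at distance at least $\theta$ from both ends of $\zeta$.
\end{itemize}
In that case, let $A'$ consist of $\eta'$ followed by $\zeta$ from $b$ until it leaves $B(y,\rho)$, and let $\omega'$ consist of $\eta''$ followed by $\zeta[a,b]$. The \emph{value} of the experiment is
\[
\psi_{v,\rho}(A'-y,\ \omega'-y)(\zeta[a,b]-y).
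\]
An unsuccessful experiment has value zero. Let $\Phi_{\theta,\rho}(\zeta)$ be the supremum over $v$ of the essential supremum of the value, where $y$ is distributed according to Lebesgue measure and $Z',Z''$ have their own laws. Put
\[
\Phi(\zeta):=\sup_{\theta\in\Q_+}\limsup_{\rho\to0}\Phi_{\theta,\rho}(\zeta).
\]
This function is Borel and translation invariant.

Now let $\zeta$ be a sub-arc of $\hg$, and fix $\theta$. The curve $\hg$ is simple and transient. So, for small $\rho$, the points of $\zeta$ at distance at least $\theta$ from its ends are more than $3\rho$ away from $\hg\setminus\zeta$. In a successful experiment, $\eta'$ and $\eta''$ are then also the second and third branches of Wilson's algorithm in the order $0,y,x$. Moreover, $A'=A^{y,\rho}$ and $\omega'=\omega$. By \eqref{eq:psi} and Fubini's theorem, almost every successful experiment has value $\nu(\hg[a,b])$. The exceptional null set does not depend on $\zeta$. Hence $\Phi(\zeta)\leq\nu(\zeta)$.

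Conversely, $\hg$ is regular. So, for small $\theta$ and $\rho$, a set of experiments of positive measure is successful with $a$ and $b$ close to any two prescribed interior points of $\zeta$. As $\nu$ has no atoms, $\Phi(\zeta)=\nu(\zeta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

In this subsection the lattice is $\Z^3$, and $\hg$ has its natural parametrisation.

\emph{Step 1: a ratio limit in the continuum.} Let $\hg_{u,\eps}$ be the parametrised curve $t\mapsto\hg(u+t)-\hg(u)$, stopped in both time directions on leaving $B(\eps)$. For $0<r<|z|/2$, let $\hg^{z,r}$ be the compact subset of $\mathbb S^3$ obtained from $\hg\cup\{\infty\}$ by deleting the part strictly between its first and last visits to $\overline B(z,2r)$.

We claim that there are probability measures $p_\eps$, for $\eps$ in a sequence tending to zero, such that
\begin{equation}\label{eq:ratio}
\bE\Big[H(\hg^{z,r})\int f(\hg(u))F(\hg_{u,\eps})\,du\Big]=\big(1+O((\eps/r)^\alpha)\big)\,p_\eps(F)\ \bE\big[H(\hg^{z,r})\sigma(f)\big].
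\end{equation}
Here $z\in\Q^3$, the radius $r$ avoids a countable set, and $\eps/r$ is small. The functions $H,f,F$ are non-negative, $H$ is continuous on the space of compact subsets of $\mathbb S^3$, $f$ is continuous and supported in $B(z,r)$, and $F$ is Borel. The implied constant is absolute.

To prove this, let $\gamma$ be LERW on $\delta\Z^3$ from $0$, in a box $D$ so large that $\gamma$ agrees with the infinite LERW inside $B(1/\delta)$ except with probability $\delta^{10}$. Let $\gamma^-$ be the part of $\gamma$ up to its first visit to $\overline B(z,2r)$, let $\gamma^+$ be the part from its last visit, and let $\eta$ be the part in between. By \eqref{eq:gibbs}, given $\gamma^\pm$, the path $\eta$ has weight proportional to $p(\eta)e^{m_{D'}(\eta)}$, where $D'=D\setminus(\gamma^-\cup\gamma^+)$.

We cannot yet apply \ref{I4}, because the complement of $D'$ need not be connected. Choose a coordinate half-line $l$ from $0$ that misses $\overline B(z,2r)$, and weight the law of $\gamma$ by
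\[
w:=\mathbf 1_{\{\eta\cap l=\emptyset\}}e^{-m_{D'}(\eta,l)} .
\]
This replaces $D'$ by $D'\setminus l$. The component of $D'\setminus l$ that contains the vertices of $B(z,3r/2)$ has connected complement. We may therefore apply \ref{I4} around each vertex of $B(z,r)$, taking the least $k$ with $\delta e^k\geq\eps$. Summing over these vertices and over $\gamma^\pm$ gives the discrete version of \eqref{eq:ratio}, with the factor $w$ in both expectations. The role of $p_\eps$ is played by the image $p_{\eps,\delta}$ of $p_k$ under stopping and rescaling.

Next, $w\to1$ in probability. Indeed, given $\gamma$, the walk is recovered by inserting loops at the vertices of $\gamma$. The loops inserted at the interior vertices of $\eta$ are traversed between the first and last visits of the walk to $\overline B(z,2r)$. If $\eta$ avoids $l$, they all do so with conditional probability $\exp(-m_{D\setminus\gamma^-}(\eta\cap D',l))\leq w$. Thus $\bE(1-w)$ is at most the probability that the walk hits $l$ between those two visits. This tends to zero, since Brownian motion is transient and does not hit lines.

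By Lemma \ref{lem:height}(b) and (d), the rescaled occupation measures of bounded sets are bounded in $L^2$. Entrance and exit times are monotone in the radius. So, for all but countably many $r$ and $\eps$, the cutting operations are continuous at almost every $(\hg,u)$. By \ref{I2}, both discrete expectations therefore converge when $F$ is bounded and continuous. The discrete identity with $H=1$ shows that the measures $p_{\eps,\delta}$ are tight. Let $p_\eps$ be their limits along one sequence of meshes. This proves \eqref{eq:ratio} for bounded continuous $F$. It is a pair of inequalities between finite measures, so it extends to all non-negative Borel $F$.

\emph{Step 2: averaging.} Regard $\nu$ as a measure on the time axis. Let $J(v)$ be the maximal interval containing $v$ on which $|\hg-\hg(v)|<\eps/3$, and let $|J(v)|$ be its duration. Consider
\[
\int\frac{\mathbf 1_{\{u\in J(v)\}}}{|J(v)|}\,\nu(dv).
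\]
If $u\in J(v)$, then $\hg(J(v))\subset B(\hg(u),2\eps/3)$. Since $\nu$ is local, the integral therefore equals $F_\eps(\hg_{u,\eps})$ for a Borel function $F_\eps$, whenever $|\hg(u)|>\eps$. For continuous $f$ with compact support in $\R^3\setminus\{0\}$, Fubini's theorem gives
\[
\int f(\hg(u))F_\eps(\hg_{u,\eps})\,du=\int\Big(\frac1{|J(v)|}\int_{J(v)}f(\hg(u))\,du\Big)\nu(dv)\longrightarrow\nu(f)
\]
in $L^1$ as $\eps\to0$. Insert $F_\eps$ in \eqref{eq:ratio}. Taking $H=1$ shows that $p_\eps(F_\eps)$ converges to a finite constant $c$. Consequently, for all $z,r,H,f$ as in Step 1,
\begin{equation}\label{eq:outer}
\bE[H(\hg^{z,r})\nu(f)]=c\,\bE[H(\hg^{z,r})\sigma(f)] .
\end{equation}

\emph{Step 3: conclusion.} Let $f\geq0$ be continuous with compact support in $\R^3\setminus\{0\}$. Write $f=\sum_if_i$, with $f_i\geq0$ supported in $B(z_i,r)$, and sum \eqref{eq:outer} over $i$. Since $\hg$ is simple and transient, the deleted parts have uniformly small diameter as $r\to0$. Hence $\max_i|H(\hg^{z_i,r})-H(\hg)|\to0$ almost surely. Dominated convergence gives $\bE[H(\hg)\nu(f)]=c\,\bE[H(\hg)\sigma(f)]$. Both measures are functions of the trace and neither charges $0$, so $\nu=c\sigma$ almost surely. \qed

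\section{Proof of the scaling limit}\label{sec:proof}

\subsection{The normalisation}

\begin{lem}\label{lem:positive}
Every tame sequence has a subsequence along which Proposition \ref{prop:wilson} holds with $\nu=c\sigma$, for some constant $c\in(0,\infty)$. Along it, $L(R/\delta_n)/h(\delta_n^{-2})\to c\kappa R^\beta$ for all $R>0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:height}(b), the rescaled length of $\gamma^0$ in a bounded set is bounded in $L^2$. Propositions \ref{prop:trace} and \ref{prop:locality} and Theorem \ref{thm:unique} then give $\nu=c\sigma$, with $c\in[0,\infty)$. The $L^2$ bound also gives the convergence of the means.

Suppose that $c=0$. By translation invariance, every $\nu^x$ vanishes. Propositions \ref{prop:net} and \ref{prop:wilson} then show that, for each $R$, the rescaled $d_\U$-diameter of the set of vertices in $B(R)$ tends to zero in probability. This contradicts Lemma \ref{lem:height}(c).
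\end{proof}

\begin{prop}\label{prop:norm}
Every sequence $\delta_n\to0$ is tame.
\end{prop}

\begin{proof}
We first show that the ratio of consecutive records is bounded. If it is not, there are records $N_i\to\infty$ such that $(N_i,iN_i]$ contains no record. For each fixed integer $R\geq1$, we then have $h(R^2N_i)\leq R^{1/2}h(N_i)$ for all large $i$. Apply Lemma \ref{lem:positive} to the tame sequence $N_i^{-1/2}$. By Lemma \ref{lem:height}(b),
\[
c\kappa R^\beta=\lim_i\frac{L(R\sqrt{N_i})}{h(N_i)}\leq CR^{1/2}\qquad\text{for every integer }R\geq1,
\]
where the limit is along a subsequence. This is impossible, since $c>0$ and $\beta>1$.

Now let $m\leq N$, and let $N'$ be the last record not exceeding $N$. Then $N\leq CN'$, and $h(m)m^{-1/4}\leq h(N')N'^{-1/4}\leq Ch(N)N^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lerw} and of the last assertion of Theorem \ref{thm:main}]
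Lemma \ref{lem:positive} now applies to every sequence of meshes. It follows that $L(R/\delta)/L(1/\delta)\to R^\beta$, and that $L(1/\delta)\asymp h(\delta^{-2})$. If lengths are multiplied by $\kappa/L(1/\delta)$ rather than by $1/h(\delta^{-2})$, then the constant $c$ cancels, and every subsequential limit has $\nu=\sigma$.

With this normalisation, Lemma \ref{lem:branch} gives locally uniform convergence of $(\omega^\infty_n,\Lambda^\infty_n)$ to $(\omega^\emptyset,\Lambda^\emptyset)$, where $\omega^\emptyset(t)=\hg(\Lambda^\emptyset(t))$ and $\Lambda^\emptyset$ increases continuously from $0$ to $\infty$. The discrete curve, parametrised by length, is at $\omega_n^\infty(t)$ at time $\Lambda_n^\infty(t)$. It therefore converges locally uniformly to $\hg$.
\end{proof}

\subsection{Convergence of the tree}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the normalisation in the statement of the theorem. Proposition \ref{prop:net} remains valid with it, since $L(1/\delta)\asymp h(\delta^{-2})$. By Propositions \ref{prop:trace} and \ref{prop:wilson} and the preceding proof, the paths from any finite collection of points of $\delta\Gamma$ with distinct limits converge jointly as $\delta\to0$. They do so in their length parametrisations, and together with their merging points. The limit does not depend on $G$. We approximate the whole tree by such finite subtrees.

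Fix $\eps>0$. Choose $r$ so that $\mathbb S^3\setminus B(r)$ has diameter at most $\eps$, and so that, with probability at least $1-\eps$ for small $\delta$, the path $\gamma^0$ has length at least $1+\log(1/\eps)$ before it leaves $B(r)$. This is possible by Theorem \ref{thm:lerw}. Choose $R$ as in Corollary \ref{cor:far}. Let $M$ be the volume of $B(R)$, and put $\eps'=\eps/(1+M)$. Let $X=X_k(R+1)$ be given by Proposition \ref{prop:net} for $B(R+1)$ and $\eps'$. The three events just described hold simultaneously with probability at least $1-3\eps$, and we work on their intersection.

\emph{The path ensemble topology.} Let $\U^X=\bigcup_{x\in X}\gamma^x$. The path from any vertex $v$ to $\U^X$ has diameter $O(\eps)$ in $\mathbb S^3$. For $v\in B(R)$ this follows from the choice of $X$, and for other $v$ it holds because $\gamma^v$ avoids $B(r)$. Hence the path ensembles of $\U$ and $\U^X$ are at distance $O(\eps)$. The latter converges in distribution, to a limit that does not depend on $G$.

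\emph{The Gromov--Hausdorff--Prohorov topology.} Let $Y'$ be the subtree spanned by $X$ and the vertices of $B(R+1)$, carrying the restriction of the measure to $B(R)$. If $v\notin B(R)$, then $\gamma^v$ meets $\gamma^0$ only after $\gamma^0$ has left $B(r)$. So $v$ is at intrinsic distance at least $1+\log(1/\eps)$ from the root. Thus $\U$ and $Y'$ agree up to radius $\log(1/\eps)$, and $\Delta(\U,Y')\leq\eps$.

Independently of $\U$, sample $N$ independent uniform vertices $\xi_1,\dots,\xi_N$ of $B(R)$, and let $\xi_i'$ be a nearest point of $\delta\Gamma$ to $\xi_i$. The tree $\U$ is connected and its law is $\Gamma$-invariant, so the unscaled distances $d_\U(\xi_i,\xi_i')$ are tight. The rescaled distances therefore tend to zero in probability. Let $Y$ be the subtree spanned by $X$ and the $\xi_i'$, with mass $M/N$ at each $\xi_i'$. It contains the root, since $0\in X$. Every point of $Y'$ is joined to $Y$ by an arc of length and diameter at most $\eps'$.

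The vertices of $B(R)$ can be divided into at most $|X|$ classes of intrinsic diameter at most $2\eps'$, and their total mass tends to $M$. Apply Chebyshev's inequality to the number of samples in each class. If $N$ is large, depending only on $|X|$, $M$ and $\eps$, then the measures on $Y$ and $Y'$ are within Prohorov distance $3\eps'$ with probability at least $1-\eps$, for all small $\delta$. By \eqref{eq:subtree}, $\Delta(\U,Y)\leq C\eps$ with probability at least $1-4\eps$, where $C$ is absolute.

The points $\xi_i'$ converge in distribution to independent uniform points of $B(R)$. By the first paragraph, $Y$ converges in distribution for $\Delta_c$, and hence for $\Delta$. Its limit depends only on $R$, $k$ and $N$.

\emph{Conclusion.} The parameters $r,R,k,N$ can be chosen, in that order, to serve for both $G$ and $\Z^3$. Since $\eps$ is arbitrary, the Prohorov distance between the laws of the rescaled trees of $G$ and of $\Z^3$ tends to zero as the two meshes tend to zero, in each of the two topologies. On $\Z^3$, \ref{I2} and Lemma \ref{lem:height}(b) and (d) give $\kappa/L(1/\delta)\sim\delta^\beta$. By \ref{I1}, the trees of $\Z^3$ converge to $\underline\T$ along dyadic meshes. Hence the trees of $G$ converge to $\underline\T$ as $\delta\to0$.
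\end{proof}

\end{document}
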